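# Weighted Node Connectivity Augmentation: Beating Factor 2 for Every Fixed Connectivity

Claude

*Autonomous unpublished manuscript*

## Abstract

In Node Connectivity Augmentation, we are given a $k$-node-connected graph and a set of links with costs, and we look for a cheapest set of links that raises the connectivity to $k+1$.

For edge-connectivity, the approximation factor 2 has been beaten for all $k$ and arbitrary costs. For node-connectivity and fixed $k$, factors below 2 were known only with unit costs, and only when $k=1$ or the input graph is a cycle.

We give a deterministic $(2-\Omega(k^{-6}))$-approximation for arbitrary non-negative costs, which runs in polynomial time for every fixed $k$. It returns the best of three solutions, found by a greedy algorithm, a dynamic program, and a matroid rounding procedure. The key step is to show that when the greedy algorithm does badly, an optimal solution has a sparse structure that the other two algorithms can exploit.

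## 1 Introduction

A basic task in survivable network design is to upgrade a network, as cheaply as possible, so that it withstands one more failure than it currently does. For edge failures, the best approximation factor stood at 2 for decades. Byrka, Grandoni, and Jabal Ameli [5] improved it for unit costs, and Traub and Zenklusen [22, 23] obtained $1.5+\varepsilon$ for arbitrary costs. These results cover all values of $k$ because minimum edge cuts are represented by a cactus.

No comparable reduction is known for node failures, which are the subject of this work.

**Definition 1 (Weighted $k$-Node-CAP).** We are given a $k$-node-connected graph $G=(V,E)$ on $n$ nodes, a set of links $L\subseteq\binom V2$ such that $G+L$ is $(k+1)$-node-connected, and costs $c:L\to\mathbb Q_{\ge0}$. The task is to find a minimum-cost set $F\subseteq L$ such that $G+F$ is $(k+1)$-node-connected.

A factor of 2 is known for $k=1$ [12, 18] and $k=2$ [3]. For $k=1$ and unit costs, Nutov [21] obtained 1.91 when $G$ is a tree, a case called Block-TAP. Angelidakis, Hyatt-Denesik, and Sanità [2] obtained 1.892 for all connected graphs, later improved to 1.8596 [15]. For $k=2$ and unit costs, a factor of 1.8704 is known when $G$ is a cycle [14]. For general fixed $k$, the best factor we know of is 4 [20].

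**Our results and techniques.** We go below 2 for all fixed $k$ and all costs.

**Theorem 1.** *There is an absolute constant $\gamma>0$ such that, for every $k\ge1$, Weighted $k$-Node-CAP has a deterministic $(2-\gamma/k^6)$-approximation algorithm. Its running time is $n^{O(k^3)}$ times a polynomial in the input size.*

To our knowledge, this is the first factor below 2 for arbitrary costs at any fixed $k$, including weighted Block-TAP. For fixed $k\ge3$, we are not aware of a published 2-approximation.

We first reduce to a rooted problem whose directed version can be solved exactly. A directed solution may pay for each optimal link twice, once per direction, and our aim is to avoid a fraction of the second payments. The same starting point underlies [8, 22, 23].

The first algorithm follows Frank's dual solution for the directed problem [11]. In the spirit of Zelikovsky's relative greedy method [25], it buys a group of links whenever they remove much more dual weight than they cost. Its main use is structural. If it saves little, then the optimum, apart from a cheap exceptional set, contains no expensive *bundle*, that is, a group of links that all become usable after buying at most two links.

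The second algorithm is a dynamic program that remembers $O(k)$ links already paid for and joins subproblems by matchings. Bounds on bundles let us charge the links it pays for twice to those it pays for once.

This handles everything except separators whose removal leaves many components. The third algorithm connects those components by optimizing a coverage function over a matroid.

**Related work.** The problem is APX-hard for every fixed $k$ [19]. When $k$ is part of the input, Belgi and Nutov [4] recently obtained a factor of $17/3$, and for $k=n-4$ a factor of $3/2$ is known [13]. If every pair of nodes is a link of unit cost, the problem is solvable in polynomial time [24]. For weighted Tree Augmentation, see also [9]. Matching-type subroutines for links between different subtrees appear in [1, 10].

**Organization of material.** Section 2 sets up the rooted problem. Sections 3, 4, and 5 analyze the three algorithms, Section 6 combines them, and Section 7 discusses limitations. One proof from Section 2 is deferred to Appendix A.

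## 2 From Connectivity Augmentation to rooted cut covering

### 2.1 Reduction to rooted instances

For $S\subseteq V$, let $N(S)$ be the set of neighbors of $S$ outside $S$. Put $N[S]=S\cup N(S)$ and $S^*=V\setminus N[S]$. The set $S$ is *tight* if $S$ and $S^*$ are non-empty and $|N(S)|=k$. In that case $S^*$ and every component of $G[S]$ are also tight, with the same neighborhood as $S$.

Each link gives two opposite *arcs*, each with the cost of the link. We write $\vec K$ for the arcs of a link set $K$. An arc $a$ with head $h(a)$ *covers* $S$ if $h(a)\in S$ and its tail is in $S^*$. A link covers $S$ if one of its arcs does. A link set is feasible exactly when it covers all tight sets.

We use the standard uncrossing properties (see, e.g., [17]).

**Lemma 1.** *Let $S,T$ be tight.*

*(a) If $S\cap T$ and $S^*\cap T^*$ are non-empty, then $S\cap T$ and $S\cup T$ are tight, and $N[S\cap T]=N[S]\cap N[T]$.*

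*(b) If $S\cap T^*$ and $S^*\cap T$ are non-empty, then $S\cap T^*$ is tight, and $N[S\cap T^*]=N[S]\setminus T$.*

*Proof.* In (a), $k$-connectivity gives
$$|S|+|T|+2k=|N[S\cup T]|+|N[S]\cap N[T]|\ge|N[S\cup T]|+|N[S\cap T]|\ge|S|+|T|+2k,$$
so equality holds throughout. For (b), apply (a) to $S$ and $T^*$. ∎

An instance is *rooted* at a set $R$ of $k+1$ nodes if there is no tight set $S$ such that both $S$ and $S^*$ meet $R$. The next lemma is proved in Appendix A.

**Lemma 2.** *Every feasible solution contains a set $F_0$ of $O(k^3)$ links such that $G+F_0$ is rooted at some set $R$.*

We can try all pairs $(F_0,R)$, so it suffices to approximate rooted instances. From now on the instance is rooted at $R$, and $F$ is a fixed optimal solution, of cost $\mathrm{OPT}$.

A *cut* is a tight set disjoint from $R$. A link set is feasible exactly when it covers all cuts. If two cuts $S,T$ intersect, the computation in Lemma 1 gives $|N(S\cup T)|\le k$, so some node of $R$ lies in $S^*\cap T^*$. Hence, for intersecting cuts,
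$$S\cap T\text{ and }S\cup T\text{ are cuts, and }N[S\cap T]=N[S]\cap N[T].\tag{1}$$

The maximal cuts contained in a set $W$ are its *regions*. By (1), they are pairwise disjoint. For an arc set $J$, let $\mathcal F_J$ be the family of cuts not covered by $J$. It is also closed under union and intersection of intersecting members.

The smallest and largest member of $\mathcal F_J$ that lies in $W$ and contains a given node can be found in time $n^{O(k)}$. To do so, try every neighborhood $Z$ and compute reachability along $J$ among the components of $G-Z$. This implements all tests on cuts used below.

### 2.2 A laminar dual solution

Fix an arc set $J$. Define the *weight* of each $S\in\mathcal F_J$, in order of increasing size, by
$$y_S=\min_{a\in\vec L\text{ covering }S}\Big(c(a)-\sum_{T\in\mathcal F_J:\ h(a)\in T\subsetneq S}y_T\Big).\tag{2}$$
Let $a_S$ attain the minimum. Then $c(a_S)$ equals the total weight of the members of $\mathcal F_J$ that lie in $S$ and contain $h(a_S)$. A cut is *positive* if its weight is positive. The following is a form of Frank's theorem [11], which we prove for completeness.

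**Lemma 3.** *The weights are non-negative, and the positive cuts form a laminar family. The cuts covered by any arc $a\in\vec L$ have total weight at most $c(a)$. In polynomial time, one can compute the positive cuts with their weights, and a link set of cost at most $\sum_Sy_S$ covering $\mathcal F_J$.*

*Proof.* We prove the first sentence by induction on size. Let $a$ cover $S$. The positive proper subsets of $S$ containing $h(a)$ form a chain. By (2), applied to its largest member, the chain has weight at most $c(a)$. Thus $y_S\ge0$.

If $S,T$ intersect and neither contains the other, then by (1) the arc $a_{S\cap T}$ covers one of them, and (2) forces that one to have weight 0. This gives laminarity. The bound for an arc follows from (2), applied to the largest positive cut that it covers.

We discover the positive cuts one at a time. Call an arc *saturated* if the discovered cuts that it covers have total weight equal to its cost. No saturated arc covers an undiscovered positive cut. Take a minimal $S\in\mathcal F_J$ covered by no saturated arc, and stop if there is none. Since $a_S$ is unsaturated, $S$ contains an undiscovered positive cut. By minimality the only such cut is $S$, so we can evaluate (2). There are at most $2n$ rounds.

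To find the cover, start with $W=V\setminus R$. Repeatedly take a maximal member $M\subseteq W$ of $\mathcal F_J$, buy $a_M$, and delete its head from $W$. This arc covers all members that cease to lie in $W$, and its cost is their total weight. ∎

### 2.3 Large shredders

Adapting a term from [7], we call a set $Z$ of $k$ nodes a *large shredder* if $G-Z$ has at least $k+2$ components. One of them, the *root component*, contains $R\setminus Z$. The others are the *branches* of $Z$, and $U_Z$ is their union. Every non-empty union of branches is a cut.

**Lemma 4.** *Let $Z$ be a large shredder. Every cut contains $U_Z$, or lies in one component of $G-Z$, or is a union of branches.*

*Proof.* Let $S$ be a cut. Some component of $G-Z$ avoids $N(S)$, so it lies in $S$ or in $S^*$. Its neighborhood is $Z$, so the other of these two sets, call it $X$, avoids $Z$.

All components of $G[X]$ have neighborhood $N(S)$. If $X$ meets two components of $G-Z$, it follows that $N(S)=Z$, so $S$ is a union of branches. Otherwise $X$ lies in one component. If $X=S$, we are done. If $X=S^*$, then $X$ meets $R$ and so lies in the root component. In that case $U_Z\subseteq X^*=S$. ∎

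An *inner link* of $Z$ joins two different branches. An *exit* of $Z$ is a link joining a branch to the root component. Lemma 4 has three consequences.

- **(S1)** If $Z\ne Z'$ and $|U_Z|\le|U_{Z'}|$, then $U_Z$ is disjoint from $U_{Z'}$ or lies in a branch of $Z'$.
- **(S2)** A link is an inner link of at most one $Z$, since the smallest cut containing its ends then has neighborhood $Z$.
- **(S3)** If $e$ is an exit of $Z$, then every cut that contains an end of $e$ and is not covered by $e$ contains $U_Z$.

## 3 The greedy algorithm

In this section, $y$ denotes the weights for $J=\emptyset$, and $Y$ is their sum.

The algorithm maintains a set $W$, initially $V\setminus R$. A cut is *alive* while it lies in $W$, and it is *killed* in the step in which this stops being true. A link $e$ is *unlocked* by a link set $K_0$ if $K_0\cup\{e\}$ covers every alive cut containing an end of $e$. A positive cut is *open* if it contains an alive cut and also a node deleted in a forced step, as defined next.

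> **Algorithm 1.** Repeat the following while some cut is alive.
>
> 1. For each $K_0\subseteq L$ with $|K_0|\le2$, run this trial. Start with $K=H=\emptyset$ and scan the links unlocked by $K_0$. Add a link $e$ to $K$, and its ends to $H$, if the alive cuts that contain an end of $e$ and avoid $H$ have weight at least $\frac32c(e)$. The trial *succeeds* if, at the end, the alive cuts meeting $H$ have weight more than $12c(K_0)$.
> 2. *(Profitable step.)* If some trial succeeds, buy its $K_0\cup K$ and delete its $H$ from $W$.
> 3. *(Forced step.)* Otherwise, let $X$ be the smallest open cut, or $X=V\setminus R$ if there is none. Take a region $M$ of $W\cap X$, buy $a_M$, and delete its head from $W$.

By induction, every open cut contains the node deleted in the latest forced step. The open cuts therefore form a chain, and *each forced step deletes a node that lies in all open cuts*.

Every step covers the cuts that it kills. This is immediate except for a forced step with $X$ open. There $M\subsetneq X$ and $y_X>0$, so by Lemma 3 the arc $a_M$ does not cover $X$. Its tail thus lies in $N[X]\setminus N[M]$. If an alive cut $S$ contains its head, then $S\cap X\subseteq M$, and (1) shows that the tail lies outside $N[S]$.

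### 3.1 Good and bad links

A positive cut is *private* to $e\in F$ if $e$ is the only link of $F$ covering it. If such a cut is killed in a forced step, we say that $e$ *loses* it. Call $e$ *good* if the cuts it loses have weight more than $\frac74c(e)$, and *bad* otherwise. Let $F_{\rm bad}$ be the set of bad links.

**Proposition 1.** *Algorithm 1 returns a solution of cost at most $2\,\mathrm{OPT}-c(F_{\rm bad})/16$.*

*Proof.* A forced step costs at most the weight it kills. A profitable step costs at most $\frac23+\frac1{12}=\frac34$ times the weight it kills. If profitable steps kill total weight $\Gamma$, the cost is therefore at most $Y-\Gamma/4$.

A link $e$ covers weight at most $2c(e)$. Hence $Y\le2\,\mathrm{OPT}$, and the private cuts have weight at least $2Y-2\,\mathrm{OPT}$. Bounding the total weight of lost cuts from both sides gives
$$2Y-2\,\mathrm{OPT}-\Gamma\le2\,\mathrm{OPT}-c(F_{\rm bad})/4.$$
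Adding $2Y\le4\,\mathrm{OPT}$ yields $4Y-\Gamma\le8\,\mathrm{OPT}-c(F_{\rm bad})/4$. ∎

**Lemma 5.** *No two good links share an end.*

*Proof.* By Lemma 3, each arc of a good link covers a private cut. If two good links shared an end $u$, they would have private cuts $S\subseteq S'$ containing $u$. The link covering $S'$ would also cover $S$, a contradiction. ∎

### 3.2 Bundles of good links are cheap

**Definition 2.** A *bundle* is a set $B\subseteq F$, together with one *marked* end of each link and an optional *center* $z\in F\setminus B$, with the following property. For every $e\in B$, each cut that contains an end of $e$ and is covered by neither $e$ nor $z$ contains all marked ends.

Every subset of a bundle is a bundle with the same center. Put $\beta=k+98$.

**Lemma 6.** *Let $B$ be a bundle of good links. If its links and its center each cost at most $\theta$, then $c(B)\le\beta\theta$.*

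*Proof.* Call $e\in B$ *special* if one of its private cuts contains all marked ends. At most one link is special. Indeed, two such cuts are nested, and the link covering the larger one has its marked end in the smaller one, so it covers both.

By Definition 2, a private cut of a non-special link contains no end of another link of $B$. By laminarity, private cuts of different non-special links are disjoint. Thus at most one non-special link loses a cut in any forced step.

Number the non-special links $e_1,e_2,\dots$ in the order in which they first lose a cut, and let $S_j$ be a cut lost by $e_j$ at that time. We may assume that there are at least $k+2$ of them. Consider the moment just before the forced step that kills $S_{k+2}$.

Let $j\le k+1$. The cut $S_j$ does not contain the node about to be deleted, so it is not open. It therefore contains no alive cut. By (1), the end $u_j$ of $e_j$ in $S_j$ lies in no alive cut.

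We now find a set $K_0$ that unlocks all of $B$. Put the center, if any, in $K_0$. If no alive cut contains all marked ends, this suffices by Definition 2. Otherwise, all marked ends lie in one region $M$ of $W$. The distinct nodes $u_1,\dots,u_{k+1}$ lie outside $M$, so some $u_j$ lies outside $N[M]$. Then $e_j$ covers every alive cut containing all marked ends, and adding $e_j$ to $K_0$ suffices.

Let $B'=\{e_j:j\ge k+2\}$. All cuts that links of $B'$ ever lose are still alive. Consider the final set $H$ of the trial for $K_0$. For each $e\in B'$, the alive cuts that contain an end of $e$ and avoid $H$ have weight at most $\frac32c(e)$. Since these links are good, the alive cuts meeting $H$ have weight at least $c(B')/4$. The trial failed, so $c(B')\le48c(K_0)\le96\theta$. Finally, $B\setminus B'$ has at most $k+2$ links. ∎

## 4 A dynamic program for the ordinary links

For a large shredder $Z$, let $F_Z$ be the set of its inner links that belong to $F$. If $F_Z\ne\emptyset$, fix a most expensive link in it. Call a good link *ordinary* if it belongs to no $F_Z$ or is one of these fixed links. Let $F_{\rm ord}$ be the set of ordinary links.

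**Proposition 2.** *A solution of cost at most $2\,\mathrm{OPT}-\Omega(k^{-5})\,c(F_{\rm ord})$ can be computed with $n^{O(k)}$ arithmetic operations.*

### 4.1 The recurrence

Call a cut *plain* unless it is a union of two or more branches of a large shredder. There are $n^{O(k)}$ plain cuts. A *matching* on a family of disjoint cuts is a set of links, each joining two of the cuts, such that each cut is touched by at most one link.

Put $t=k+4$. A *state* $(M,Q)$ consists of a cut $M$ and a set $Q$ of at most $t$ arcs with heads in $M$. These arcs are regarded as already paid for. For larger $Q$, the value $\Phi(M,Q)$ means the minimum over its $t$-element subsets. For a state, $\Phi(M,Q)$ is the minimum value of the following choices.

**If $M$ is plain,** choose a set $K$ of at most two links and a set $H\subseteq M$ with $1\le|H|\le t$, such that $Q\cup\vec K$ covers every cut in $M$ that meets $H$. Then choose a matching $P$ on the regions $M_1,\dots,M_m$ of $M\setminus H$. The value is
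$$c(K)+c(P)+\sum_j\Phi(M_j,Q_j),$$
where $Q_j$ consists of the arcs of $Q\cup\vec K\cup\vec P$ with head in $M_j$.

**If $M$ is not plain,** choose a set $K$ of at most one link and an order $C_1,\dots,C_m$ of the branches in $M$. For each $j$, choose an arc $a_j$ with head in $C_j$ that covers $C_j\cup\dots\cup C_m$. The value is
$$c(K)+\sum_{j:\,a_j\notin Q\cup\vec K}c(a_j)+\sum_j\Phi(C_j,Q_j\cup\{a_j\}),$$
where $Q_j$ consists of the arcs of $Q\cup\vec K$ with head in $C_j$.

> **Algorithm 2.** In an *initial step*, choose a matching $P$ on the regions $M_j$ of $V\setminus R$ minimizing $c(P)+\sum_j\Phi(M_j,Q_j)$, where $Q_j$ consists of the arcs of $\vec P$ with head in $M_j$. Return all links paid for in the resulting recursion.

By induction on $|M|$, the links paid for in state $(M,Q)$ and below it, together with $Q$, cover all cuts in $M$. For non-plain $M$ this uses Lemma 4: a cut in $M$ lies in one branch or is a union of branches, and such a union is covered by the arc chosen for its first branch. The output is therefore feasible.

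For fixed $K$ and $H$, the best $P$ is found by weighted matching. In the non-plain case, the tail of $a_j$ must lie in an earlier branch or in $M^*$. For fixed $K$, the best choice is thus a minimum-cost arborescence on the branches, with $M^*$ as root.

A non-plain cut is needed only as a region of $V\setminus R$, or of $M\setminus H$ with $M$ plain. Hence only $n^{O(k)}$ states arise.

### 4.2 Spans

The *span* $\sigma(a)$ of an arc $a$ is the smallest cut that contains $h(a)$ and is not covered by $a$. If there is no such cut, put $\sigma(a)=V$. Thus a cut containing $h(a)$ is covered by $a$ exactly when it does not contain $\sigma(a)$.

For a link $f$ with arcs $b,b'$, put $I(f)=\sigma(b)\cap\sigma(b')$. This set is empty, a cut, or $V$. We say that $f$ is *inside* a cut $M$ if both ends lie in $M$. In that case both spans are contained in $M$.

**Lemma 7.** *There is a set $F'\subseteq F_{\rm ord}$ with $c(F')\ge c(F_{\rm ord})/(2k+1)$ and the following property. If $e,f\in F'$ are distinct and $a$ is an arc of $e$ with $h(a)\in I(f)$, then $\sigma(a)\subseteq I(f)$ or $f$ has an end in $N[\sigma(a)]$.*

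*Proof.* For distinct ordinary links, write $e\to f$ if some arc $a$ of $e$ violates the property. Then $\sigma(a)$ and $I(f)$ are both cuts.

We claim that $\sigma(a)\subseteq N[I(f)]$. Otherwise, by (1), $f$ has an arc $b$ such that $\sigma(b)$ is a cut and $\sigma(a)$ meets $\sigma(b)^*$. Both ends of $f$ lie in $\sigma(a)^*$. By Lemma 1(b), the set $\sigma(b)\cap\sigma(a)^*$ is then a cut that contains $h(b)$ and is not covered by $b$. It omits $h(a)\in\sigma(b)$, contradicting the minimality of $\sigma(b)$.

Now fix $f$, and let $A$ be the union of $I(f)$ and the spans of all violating arcs. This is a cut contained in $N[I(f)]$, so
$$|N[A]\setminus N[I(f)]|=|A|-|I(f)|\le k.$$
The tail of a violating arc $a$ lies in $N[A]$. It does not lie in $N[I(f)]$, because $\sigma(a)\not\subseteq I(f)$. By Lemma 5, at most $k$ links $e$ satisfy $e\to f$.

A digraph with in-degrees at most $k$ has a proper coloring with $2k+1$ colors. Let $F'$ be the most expensive color class. ∎

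### 4.3 Following the optimal solution

We describe one set of choices in the recurrence, using only links of $F$. Some links of $F'$ become *tracked*: they are paid for once, and both arcs are passed down. Other links are paid for one arc at a time. Each state $(M,Q)$ that we reach satisfies two invariants.

- $Q$ consists of all tracked arcs with head in $M$, and at most one further arc, the *helper*. The helper covers $M$.
- No link inside $M$ has been paid for yet.

We first specify all choices other than the matchings.

**Case 1: $M$ is plain and some tracked arc covers $M$.** Let $K=\emptyset$, and let $H$ consist of the heads of all tracked arcs covering $M$.

**Case 2: $M$ is plain and no tracked arc covers $M$.** If there is no helper, pay for an arc of $F$ covering $M$ and make it the helper. Let $w$ be the head of the helper.

- **(2a)** If no $e\in F'$ inside $M$ has $w\in I(e)$, let $H=\{w\}$.
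- **(2b)** Otherwise, among the arcs of all such links, choose $a$ with $|\sigma(a)|$ maximum. Pay for its link, track it, and let $H=\{h(a)\}$.

The choice in (2b) is allowed. A cut in $M$ that contains $h(a)$ and is not covered by $a$ contains $w$, so the helper covers it.

**Case 3: $M$ is not plain.** By the definition of ordinary links, at most one link of $F'$ joins two branches in $M$. If it exists, pay for it and track it. Then repeatedly take an arc of $F$ covering the union of the remaining branches, starting with the helper if there is one, and put the branch containing its head next in the order. If this arc is untracked, it is the helper of that branch.

In Cases 1 and 2 and in the initial step, we will also track a matching of links of $F'$ that were inside $M$ (any links of $F'$ in the initial step). The invariants are preserved.

We check that the states stay within the size limit. A tracked arc of $Q$ that does not cover $M$ has its tail in $N(M)$, so by Lemma 5 there are at most $k$ such arcs. After Case 1 or 2, each new state therefore has at most $k+2$ tracked arcs. Case 3 adds at most one more and produces only plain cuts. Including the helper, $|Q|\le k+4=t$.

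**Choosing the matchings.** Consider a step in Case 1 or 2. A still untracked link of $F'$ is *split* in this step if it is inside $M$ but inside no region of $M\setminus H$.

Write $H=\{h_1,\dots,h_r\}$, where $r\le k+3$, and put $W_i=M\setminus\{h_1,\dots,h_i\}$. The *stage* of a split link $f$ is the first $i$ such that $f$ is inside no region of $W_i$. We call $f$ *released* if $h_i\in I(f)$, and a *boundary link* otherwise.

The initial step has a single stage, with $W_1=V\setminus R$. It splits the links of $F'$ that are inside no region. Such a link is released if $I(f)=V$, and is a boundary link otherwise.

The *candidates* of a step are its boundary links, together with one most expensive released link from each stage that has any.

**Lemma 8.** *Consider the candidates of a step that have both ends in the new regions. Each new region is touched by at most $\Delta=(k+3)(k^2+k+1)$ of them.*

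*Proof.* Let $f$ be such a candidate, and suppose that it is a boundary link of stage $i$. One of its spans is contained in $W_i$. Hence its ends lie in distinct regions of $W_i$, and one end is a neighbor of the region containing the other.

Fix a region $A$ of $W_i$. By Lemma 5, at most $k$ of these links have one end in $A$ and the other in $N(A)$. For any remaining link touching $A$, its end in $A$ lies in $N(A')$, where $A'$ is the region of its other end. Such a region $A'$ meets $N(A)$. There are thus at most $k$ choices of $A'$, each accounting for at most $k$ links.

Every new region lies in a region of $W_i$. Adding one released link per stage and summing over the stages gives the bound. ∎

These candidates can be partitioned into $2\Delta$ matchings by greedy edge coloring. We choose the most expensive of them as $P$, and track its links.

**Lemma 9.** *Let $f$ be the most expensive released link of a stage. In the initial step, the released links cost at most $\beta c(f)$ in total. In any other stage $i$, the node $h_i$ is the head of a tracked arc $a$, and the released links cost at most $(\beta+k)(c(f)+c(a))$ in total.*

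*Proof.* A link released in the initial step covers every cut containing one of its ends. These links form a bundle without a center, and Lemma 6 applies.

Case (2a) releases nothing, so in the remaining cases $h_i=h(a)$ for a tracked arc $a$. We claim that every released link $g$ has an end in $N[\sigma(a)]$. By Lemma 7, we need only consider the possibility that $\sigma(a)\subseteq I(g)$.

In Case 1 this is impossible, since $I(g)\subseteq M$ and $a$ covers $M$. In Case (2b) it implies $w\in I(g)$. By the choice of $a$, both spans of $g$ then equal $\sigma(a)$, so the claim holds.

At most $k$ released links have an end in $N(\sigma(a))$. Mark an end in $\sigma(a)$ of each of the others. They form a bundle whose center is the link of $a$. Indeed, a cut that contains an end of $g$ and is not covered by $g$ contains $I(g)$, and hence $h(a)$. If $a$ does not cover it either, then it contains $\sigma(a)$. Lemma 6 finishes the proof. ∎

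### 4.4 The proof of Proposition 2

An untracked arc is paid for at most once, because afterwards it is the helper of every state containing its head.

Call a link *saved* if it is tracked, or if it is split in a step that leaves one of its ends outside all new regions. By the second invariant, a saved link is paid for at most once. If the saved links have total cost $s$, our choices therefore have value at most $2\,\mathrm{OPT}-s$.

Let $D$ be the set of all candidates. The choice of matchings gives $c(D)\le2\Delta s$. Every link of $F'$ is eventually tracked or split, and the head of each tracked arc is deleted at most once. By Lemma 9,
$$c(F')\le s+c(D)+(\beta+k)\big(c(D)+2s\big)=O(k^4)\,s.$$
Lemma 7 now gives $s=\Omega(k^{-5})\,c(F_{\rm ord})$. ∎

## 5 Connecting the branches of large shredders

It remains to treat instances in which almost all of the optimal cost lies in the sets $F_Z$.

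**Proposition 3.** *For fixed $k$, one can compute in polynomial time a solution of cost at most $\frac{11}6\mathrm{OPT}+O(k)\big(c(F_{\rm bad})+c(F_{\rm ord})\big)$.*

### 5.1 The algorithm

Put $q=40\beta+1$. Let $K$ be a set of inner links and exits of a large shredder $Z$, and view it as a graph whose nodes are the components of $G-Z$. A *group* of $K$ is the union of the branches in a connected component of this graph that does not contain the root component. We say that $K$ *almost connects* $Z$ if it has at most $q$ groups.

Let $\theta(K)$ be the largest cost of an inner link in $K$, or 0 if there is none. Given the weights on $\mathcal F_J$, let $p(K)$ be the total weight of the cuts that lie in a branch of $Z$ and contain an end of an inner link in $K$.

> **Algorithm 3.** Start with $J=\emptyset$. Process the large shredders $Z$ by increasing $|U_Z|$, as follows.
>
> 1. Compute the weights on $\mathcal F_J$.
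> 2. Find a set $K_Z$ that almost connects $Z$ and satisfies, for every $K$ that almost connects $Z$,
> $$c(K_Z)-p(K_Z)+2q\,\theta(K_Z)\le c(K)-(1-1/\mathrm e)\,p(K)+2q\,\theta(K).\tag{3}$$
> 3. Buy $K_Z$, and add to $J$ its arcs with head in $U_Z$.
>
> Finally, cover $\mathcal F_J$ using Lemma 3.

Step 2 uses the following standard consequence of pipage rounding [6] (see also [16]).

**Fact 1.** *Given a matroid, a linear cost $c$, and an explicit weighted coverage function $p$, one can find in deterministic polynomial time a base $B$ such that $c(B)-p(B)\le c(B')-(1-1/\mathrm e)p(B')$ for every base $B'$.*

Indeed, write $p(B)=\sum_iy_i\min\{1,|B\cap E_i|\}$, and maximize $(1-1/\mathrm e)\sum_iy_i\min\{1,x(E_i)\}-c\cdot x$ over the base polytope. The multilinear extension of $p-c$ is at least this objective, and pipage rounding reaches a base without decreasing the extension.

To obtain (3), try each threshold $\theta$, allowing only inner links of cost at most $\theta$, and keep the outcome that minimizes the left side. If $Z$ has $m$ branches, the almost connecting sets are the spanning sets of a graphic matroid truncated to rank $\max\{0,m-q\}$. To represent spanning sets by bases, add for each link a rank-one direct summand consisting of a copy of the link and a dummy element that costs and covers nothing.

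### 5.2 A comparison solution for each shredder

Two distinct links are *co-exits* if they are exits of a common large shredder. Call $e\in F$ *crowded* if it is bad, or if it has at least $q-1$ good co-exits of cost at least $c(e)$. Let $F_{\rm cr}$ be the set of crowded links.

**Lemma 10.** *Each large shredder has at most $q-1$ uncrowded exits in $F$, and $c(F_{\rm cr})\le c(F_{\rm bad})+\mathrm{OPT}/40$.*

*Proof.* For the first claim, apply the definition to the cheapest uncrowded exit.

For the second, fix a good link $z$. For each good co-exit $e$ of $z$ with $c(e)\le c(z)$, choose a common shredder $Z$ and mark the end of $e$ in $U_Z$. By (S3), a cut that contains an end of $e$ and is not covered by $e$ contains an end of $z$. If $z$ does not cover it either, then by (S3) it contains all marked ends.

These links therefore form a bundle with center $z$, and they cost at most $\beta c(z)$ by Lemma 6. Summing over $z$ counts each good crowded link at least $q-1=40\beta$ times. ∎

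For each branch of $Z$ that is touched by a crowded exit, select one such exit. Discard the most expensive selected link, and let $X_Z$ be the set that remains.

**Lemma 11.** *The set $F_Z\cup X_Z$ almost connects $Z$, and $\sum_Zc(X_Z)\le2c(F_{\rm cr})$.*

*Proof.* Each group of $F_Z\cup X_Z$ is a cut, and a link of $F$ covering it must be an exit. The group is thus touched by an uncrowded exit or by the discarded one. By Lemma 10, there are at most $q$ groups.

For $\tau>0$, let $A_\tau$ be the set of ends of crowded links of cost at least $\tau$. If $m_Z$ branches of $Z$ meet $A_\tau$, then $X_Z$ has at most $\max\{0,m_Z-1\}$ links of cost at least $\tau$. By (S1), the sets $U_Z$ and their branches form a laminar family, so $\sum_Z\max\{0,m_Z-1\}\le|A_\tau|$. Integrating over $\tau$ gives the bound. ∎

### 5.3 The proof of Proposition 3

**Owners.** Start with $W=V\setminus R$. Repeatedly choose an arc of $F$ covering a region of $W$, and delete its head, until no region remains. The *owner* of a cut is the first chosen arc whose head lies in it. The owner covers the cut. Moreover, if an arc owns $S$ and its head lies in a cut $T\subseteq S$, then it owns $T$.

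An arc of $F$ is *exempt at $Z$* if it owns $U_Z$, or owns a group of $K_Z$, or belongs to an uncrowded exit of $Z$ and has its head in $U_Z$. At most $2q$ arcs are exempt at $Z$.

**Credits.** When $Z$ is processed, credit the weight of each cut counted in $p(K_Z)$ to its owner, unless the owner is exempt at $Z$. Each such cut leaves $\mathcal F_J$ in this iteration. Let $d(a)$ be the total credit of an arc $a$, and let $r(a)$ be the final weight of the surviving cuts that it owns. The algorithm pays at most $\sum_Zc(K_Z)+\sum_ar(a)$.

The positive cuts that are counted in $p(K_Z)$ and owned by one arc form a chain in a branch. The smallest contains an end of an inner link of $K_Z$, and one arc of that link covers the whole chain. By Lemma 3, the chain has weight at most $\theta(K_Z)$. Consequently,
$$\sum_ad(a)\ge\sum_Z\big(p(K_Z)-2q\,\theta(K_Z)\big).\tag{4}$$

Let $\ell_Z(a)$ be the weight, at the start of iteration $Z$, of the cuts owned by $a$ that lie in a branch of $Z$. By Lemma 3, $\ell_Z(a)\le c(a)$.

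**Lemma 12.** *Every arc $a$ of $F$ satisfies $r(a)+d(a)\le c(a)$. If $a$ belongs to an uncrowded link of $F_Z$ and is not exempt at $Z$, then $r(a)+d(a)\le\ell_Z(a)$.*

*Proof.* Let $S$ be a cut in a branch of $Z$. By (S1), every arc with head in $S$ that enters $J$ in iteration $Z$ or later covers $S$. While $S$ survives, it therefore loses none of its subsets in $\mathcal F_J$, and by (2) its weight does not change.

Suppose that $h(a)\in U_Z$ and that $a$ is not exempt at $Z$. Then $a$ owns no superset of $U_Z$ and no union of groups of $K_Z$. All other unions of branches are covered by the arcs added in iteration $Z$. By Lemma 4, every cut owned by $a$ that survives this iteration lies in a branch. Hence $r(a)$, plus the credit received by $a$ from iteration $Z$ onward, is at most $\ell_Z(a)$.

For the first claim, apply this to the first iteration in which $a$ receives credit. If there is none, use Lemma 3.

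For the second claim, it remains to see that $a$ receives no credit before iteration $Z$. If an earlier $Z'$ has $h(a)\in U_{Z'}$, then $U_{Z'}$ lies in a branch of $Z$. Thus $a$ covers $U_{Z'}$, its link is an uncrowded exit of $Z'$, and $a$ is exempt at $Z'$. ∎

**Summing up.** Put $F_Z^\circ=F_Z\setminus F_{\rm cr}$ and $\theta_Z=\theta(F_Z)$. Let $\ell_Z$ be the sum of $\ell_Z(a)$ over the arcs of $F_Z^\circ$. Then
$$\ell_Z\le2c(F_Z^\circ)\qquad\text{and}\qquad p(F_Z\cup X_Z)\ge\ell_Z.$$
An arc of $F_Z$ can be exempt at $Z$ only by owning a group, so at most $q$ of these arcs are exempt. By (S2) and Lemma 12,
$$\sum_a\big(r(a)+d(a)\big)\le2\,\mathrm{OPT}-\sum_Z\big(2c(F_Z^\circ)-\ell_Z-q\theta_Z\big).$$
Combine this with (4), and with (3) for $K=F_Z\cup X_Z$. Since $1-2/\mathrm e>1/4$, the algorithm pays at most
$$\begin{aligned}
&2\,\mathrm{OPT}+\sum_Z\Big(c(F_Z)+c(X_Z)+\frac{\ell_Z}{\mathrm e}-2c(F_Z^\circ)+3q\theta_Z\Big)\\
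&\qquad\le2\,\mathrm{OPT}+\sum_Z\Big(c(F_Z\cap F_{\rm cr})+c(X_Z)+3q\theta_Z-\tfrac14c(F_Z^\circ)\Big).
\end{aligned}$$

Let $\eta=c(F_{\rm bad})+c(F_{\rm ord})$. By the definition of ordinary links,
$$\sum_Z\theta_Z\le\eta\qquad\text{and}\qquad\sum_Zc(F_Z^\circ)\ge\mathrm{OPT}-c(F_{\rm cr})-c(F_{\rm ord}).$$
With Lemmas 10 and 11, the cost is at most
$$\tfrac74\mathrm{OPT}+\tfrac{13}4c(F_{\rm cr})+\tfrac14c(F_{\rm ord})+3q\eta\le\big(\tfrac74+\tfrac{13}{160}\big)\mathrm{OPT}+(3q+4)\eta.$$
Since $\frac74+\frac{13}{160}<\frac{11}6$ and $q=O(k)$, Proposition 3 follows. ∎

## 6 The proof of Theorem 1

Run Algorithms 1, 2, and 3 on the rooted instance, and return the cheapest solution.

Suppose that the first two solutions both cost more than $(2-\delta)\mathrm{OPT}$. Propositions 1 and 2 give
$$c(F_{\rm bad})\le16\delta\,\mathrm{OPT}\qquad\text{and}\qquad c(F_{\rm ord})=O(k^5\delta)\,\mathrm{OPT}.$$
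By Proposition 3, the third solution costs at most $(\frac{11}6+O(k^6\delta))\mathrm{OPT}$. This is at most $(2-\delta)\mathrm{OPT}$ when $\delta=\gamma/k^6$ and $\gamma$ is a sufficiently small absolute constant.

Each algorithm runs in time $n^{O(k)}$ times a polynomial in the input size. Trying all pairs $(F_0,R)$ from Lemma 2 multiplies this by $n^{O(k^3)}$. The approximation factor is preserved because, for the correct pair, $F_0$ is part of an optimal solution. ∎

## 7 Limitations of the analysis

The improvement over 2 is small, and we have not optimized it. We do not obtain an improvement independent of $k$, nor polynomial time when $k$ is part of the input. One obstacle to the former is that a region can be touched by a number of boundary links that grows with $k$, while the matching uses only one of them.

The guarantee is relative to the integral optimum, and it cannot hold relative to the standard cut relaxation. For a star with $m$ leaves and unit-cost links forming a cycle on the leaves, that relaxation has value $m/2$, whereas the optimum is $m-1$.

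## A Missing proofs

### A.1 Proof of Lemma 2

Let $F$ be feasible. The tight sets of $G+F_0$ are the tight sets of $G$ not covered by $F_0$, with the same neighborhoods, so we work in $G$ throughout.

Fix nodes $r,z$, and let $\mathcal L$ be the family of tight sets $S$ with $r\in S$ and $z\in S^*$. Suppose that it is non-empty. By Lemma 1(a), it is closed under union and intersection. Let $T_0$ be its smallest member. For an arc $b$, let $\tau(b)$ be the smallest member that contains $h(b)$ and is not covered by $b$, or $V$ if there is none.

Choose a shortest sequence $b_0,\dots,b_m$ of arcs of $F$ such that
$$h(b_0)\in T_0,\qquad h(b_{i+1})\in\tau(b_i)\ \text{ for }i<m,\qquad\tau(b_m)=V.$$
Such a sequence exists. Otherwise, the union of $T_0$ and the sets $\tau(b)$ over all arcs reachable in this way would be a member of $\mathcal L$ not covered by $F$. The sequence covers $\mathcal L$, since an uncovered member would contain $T_0,\tau(b_0),\dots,\tau(b_m)$ in turn.

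Take any $k+1$ nodes. Suppose that, for each pair of them, $\mathcal L$ is empty or $m\le3k$. Then these nodes can serve as $R$, with $F_0$ the union of the sequences. We may therefore assume that $m\ge3k+1$ for some pair $r,z$.

Let $w_i$ and $v_i$ be the head and tail of $b_i$, and put $T_{i+1}=T_i\cup\tau(b_i)$ for $i<m$. These sets belong to $\mathcal L$, and $v_i\in N[T_{i+1}]$. Since the sequence is shortest, $w_{i+1}\in T_{i+1}\setminus T_i$.

**Claim.** *Let $s<m$, and let $A$ be tight with $A^*\cap T_{s+1}^*\ne\emptyset$. If $w_s\in A$ and $v_s\in N[A]$, then $w_{s+1}\in A$.*

*Proof.* By Lemma 1(a), the set $(A\cap T_{s+1})\cup T_s$ belongs to $\mathcal L$, contains $w_s$, and has $v_s$ in its closed neighborhood. It therefore contains $\tau(b_s)$, and hence $w_{s+1}$. As $w_{s+1}\notin T_s$, the claim follows. ∎

Put $l=2k+1$ and $R=\{w_0,\dots,w_k\}$, and let $F_0$ consist of the links of $b_0,\dots,b_{l-1}$. Suppose that a tight set $S$ is not covered by $F_0$, and that both $S$ and $S^*$ meet $R$.

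The sets $T_i$ grow strictly, so $|T_l^*|\ge1+m-l>k$. Thus $T_l^*\not\subseteq N(S)$. After exchanging $S$ and $S^*$ if necessary, we may assume that $S^*$ meets $T_l^*$.

Let $i\le k$ be the least index with $w_i\in S$. The claim gives $w_i,\dots,w_l\in S$, so $w_j\in S^*$ for some $j<i$. The nodes $w_{i+1},\dots,w_l$ lie outside $T_i$, and there are more than $k$ of them. Hence $S$ meets $T_i^*$. By Lemma 1(b), the set $A=T_i\cap S^*$ is tight, contains $w_j$, and satisfies $N[A]=N[T_i]\setminus S$.

Suppose that $j\le s<i$ and $w_s\in A$. Since $F_0$ does not cover $S$, we have $v_s\notin S$, and so $v_s\in N[A]$. Also $z\in A^*\cap T_{s+1}^*$, so the claim gives $w_{s+1}\in A$. By induction, $w_i\in A\subseteq S^*$, contradicting $w_i\in S$. Hence $G+F_0$ is rooted at $R$. ∎
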